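\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Assumption}{H.\!\!}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cM}{\mathcal M}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cX}{\mathcal X}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}

\begin{document}
\title{Indeterminacy and cycles for Aiyagari economies\\ with logarithmic utility}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.}
Equilibria of the Aiyagari growth model solve a discrete-time forward-backward
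system of McKean--Vlasov type. Logarithmic utility and Cobb--Douglas production
rule out multiple stationary equilibria. This paper shows that they imply neither
uniqueness nor convergence of transition paths. Fix any capital share, any
depreciation rate and any integer $d$. For every discount factor sufficiently
close to one, we construct a finite-state income process for which at least a
$d$-dimensional family of equilibria starts from the stationary wealth
distribution, and from every distribution near it. For a second income process
there is a non-constant periodic equilibrium. The multiplicity persists under
small aggregate productivity shocks, so it also occurs in Krusell--Smith
economies. The main step is to design an income process whose linearized market
clearing condition approximates a Toeplitz operator of large positive index.

\section{Introduction}

This article concerns uniqueness and long-time behaviour for the following
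system: for all integers $t\ge0$,
\begin{subequations}\label{eq:system}
\begin{align}
&a_{t+1}=R(K_t)a_t+w(K_t)e(v_t)-c_t,\qquad a_{t+1}\ge0,\quad c_t>0,
\label{eq:budget}\\
&\frac1{c_t}\ge\beta\,\E\Big[\frac{R(K_{t+1})}{c_{t+1}}\,\Big|\,\mathcal F_t\Big],
\qquad\text{with equality if }a_{t+1}>0,\label{eq:euler}\\
&K_t=\E[a_t],\qquad (a_0,v_0)\sim\mu .\label{eq:clearing}
\end{align}
\end{subequations}
The unknowns are the assets $a_t$ and consumption $c_t$ of a household, and the
aggregate capital $K_t$. The Markov chain $(v_t)$ determines the labour endowment
$e(v_t)$, the filtration $(\mathcal F_t)$ is generated by $a_0$ and $(v_t)$, and
$\beta\in(0,1)$ is the discount factor. The gross return and the wage are
\[
R(K)=\alpha K^{\alpha-1}+1-\delta,\qquad w(K)=(1-\alpha)K^\alpha,
\]
with capital share $\alpha\in(0,1)$ and depreciation rate $\delta\in(0,1]$.

These are the equilibrium conditions of the model of Aiyagari \cite{Aiy} with
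logarithmic utility and Cobb--Douglas production. Together with its extension to
aggregate shocks by Krusell and Smith \cite{KS}, it is the standard model of an
economy with uninsurable income risk. Applications routinely compute one path
from a given $\mu$ to the stationary equilibrium and treat it as the prediction
of the model (see e.g.\ \cite{ABRS,BKM}). This presupposes that the equilibrium
is unique and that it converges.

\paragraph{Challenges in analyzing transition paths.}
Existence of equilibria is proved in \cite{Miao,Cao}. Uniqueness is much better
understood for stationary equilibria than for transitions. The stationary
equilibrium is unique when relative risk aversion is at most one; see Light
\cite{Light} and, in continuous time, Achdou et al.\ \cite{AHLLM}. For higher risk
aversion, numerical examples of multiplicity appear in \cite{Acik,WY}. Huggett
\cite{Hug} derived qualitative restrictions on transitions and studied their
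convergence numerically. Uniqueness for the time-dependent system in continuous
time is among the open problems in \cite{ABLLM}.

There are two obstacles. First, markets are incomplete, so equilibria do not
solve the usual concave planning problem, and the turnpike theorems for patient
households \cite{Bew} do not apply. Second, the state variable is a probability
measure, and current saving depends on the entire future path of prices.

\paragraph{Our work.}
We answer both questions negatively, for every $(\alpha,\delta)$ and every $\beta$
close enough to one. In all our examples the income process is an irreducible
aperiodic finite Markov chain with positive endowments, and there is exactly one
stationary equilibrium.
\begin{itemize}
\item Transition paths need not be unique. Equilibria with the same initial
distribution can form a manifold, whose dimension is as large as we please when
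$\beta$ is close enough to one (Theorem \ref{thm:indet}). In particular, the
economy can leave its stationary equilibrium without any shock.
\item Transition paths need not converge. There are equilibria of least period
approximately $4/(3(1-\beta))$ (Theorem \ref{thm:cycle}).
\item With small aggregate shocks, the equilibria can form an
infinite-dimensional family. When the shocks are pure sunspots, there are
equilibria in which capital almost surely does not converge
(Theorem \ref{thm:ks}).
\end{itemize}
The examples need a large income chain and a discount factor very close to one.
They exclude general theorems on uniqueness or convergence, but make no claim
about any particular calibration.

\paragraph{Our approach and related works.}
Indeterminacy or cycles are known in overlapping generations models \cite{KL}, in
growth models with heterogeneous discount factors \cite{BF,Sor}, and under
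idiosyncratic production risk \cite{AC}. We know of no earlier proof of either
phenomenon for \eqref{eq:system}, where households have the same logarithmic
preferences and face only labour income risk.

The mechanism is as follows. Some households face a small probability of a long
spell of low income, during which they receive one delayed wage payment. Their
precautionary saving therefore reacts to a wage in the distant future. The bad
spell usually does not occur, and then the saving is spent at once. Aggregate
saving thus depends on a distant wage without being carried forward to that
date, which puts an advanced term into the market clearing condition.

Several tools come from earlier work. Income processes are tailored to a
prescribed consumption process in \cite{CD}. Recurrently binding constraints are
used in \cite{CR} to obtain wealth distributions with finite support. The winding
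number criterion for determinacy is due to Onatski \cite{Ona}, and was developed
for heterogeneous agent models by Auclert, Rognlie and Straub \cite{ARS}. The
first-order equivalence between aggregate shocks and deterministic transitions is
used in \cite{ABRS,BKM}. Our contribution is to construct income processes for
which the criterion provably fails, and to pass from the linearization to exact
equilibria.

\paragraph{Notation.}
Sequences in $\ell^2$ are indexed by $t\ge0$, and $\|\cdot\|$ is the operator norm
on $\ell^2$. For a continuous function $f(z)=\sum_if_iz^i$ on the unit circle,
let $T(f)$ be the Toeplitz operator
\[
(T(f)h)_t=\sum_{i\ge-t}f_i\,h_{t+i}.
\]
We use the following standard facts (see e.g.\ \cite[Chapter 7]{Dou} for the
first three).
\begin{itemize}
\item[(T1)] $\|f\|_\infty=\|T(f)\|\le\|T(f)+C\|$ for every compact operator $C$.
\item[(T2)] $T(f\tilde f)=T(f)T(\tilde f)$ if $\tilde f_i=0$ for all $i>0$.
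\item[(T3)] If $f$ has no zeros and has winding number $N\ge0$, then $T(f)$ is
surjective with an $N$-dimensional kernel. (In the usual convention our $T(f)$ has
symbol $f(1/z)$.)
\item[(T4)] If $\gamma(z)=(z-r)/(1-rz)$ with $r\in(-1,1)$, then $T(f\circ\gamma)$
is unitarily equivalent to $T(f)$. Indeed, $u\mapsto(\gamma')^{1/2}\,u\circ\gamma$
is unitary on $L^2$ of the circle and maps the Hardy space onto itself.
\end{itemize}
The parameters $\alpha,\delta$ are fixed throughout. Define $K^*$ by $R(K^*)=1$,
and put
\[
w^*=w(K^*),\qquad B=K^*/w^*,\qquad \sigma_r=1+\beta+\dots+\beta^{r-1}.
\]

\section{Construction and linearization of the economies}\label{sec:constr}

In this section we build a two-parameter family of income processes, and
identify the derivative of the market clearing condition as $\beta\to1$.

\begin{Definition}
An \emph{income process} is an irreducible aperiodic Markov chain on a finite set,
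with invariant law $\pi$, together with a function $e>0$ satisfying
$\sum_v\pi(v)e(v)=1$. An \emph{initial distribution} is a law $\mu$ of
$(a_0,v_0)$ with $a_0\ge0$, $0<\E[a_0]<\infty$ and $v_0\sim\pi$.

An \emph{equilibrium} from $\mu$ is a sequence $(K_t)$, bounded away from $0$ and
$\infty$, such that the adapted plan maximizing $\E\sum_t\beta^t\log c_t$ subject
to \eqref{eq:budget} satisfies \eqref{eq:clearing}. It is \emph{stationary} if
$(a_t,v_t)\sim\mu$ for all $t$.
\end{Definition}

A plan that satisfies \eqref{eq:budget}--\eqref{eq:euler} and has $a_{t+1}/c_t$
bounded is the optimal one. Indeed, for any other feasible plan $\tilde c$,
concavity and summation by parts give
\begin{equation}\label{eq:verify}
\E\sum_{t=0}^{T}\beta^t\log\frac{\tilde c_t}{c_t}
\le\E\sum_{t=0}^{T}\beta^t\,\frac{\tilde c_t-c_t}{c_t}
\le\beta^T\,\E\Big[\frac{a_{T+1}}{c_T}\Big]\longrightarrow0 .
\end{equation}
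The next statement is a version of the uniqueness theorem of \cite{Light}. A proof
in our setting is included in Appendix \ref{app:stat}.

\begin{Proposition}\label{prop:stat}
If an income process admits a stationary equilibrium with capital $K^*$, then it
admits no other stationary equilibrium.
\end{Proposition}

Our income processes are assembled from \emph{spells}. A spell is a finite rooted
tree with positive transition probabilities and an endowment $e(v)\ge0$ at each
node. Write $P(v)$ for the probability of reaching $v$ from the root, and $v^-$ for
the parent of $v$. We require a finite collection of spells to satisfy the
following condition.

\begin{Assumption}\label{H}
There are functions $\bar c>0$ and $\bar b\ge0$ on the nodes such that:
\begin{enumerate}
\item[(1)] $\bar c(v)+\bar b(v)=\bar b(v^-)+e(v)$, where $\bar b(v^-)=0$ at a
root.
\item[(2)] If $v$ is not a leaf, then
$1/\bar c(v)\ge\beta\,\E[1/\bar c(v_1)\mid v_0=v]$, with equality if $\bar b(v)>0$
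and strict inequality if $\bar b(v)=0$.
\item[(3)] If $v$ is a leaf, then $\bar b(v)=0$ and
$1/\bar c(v)>\beta/\bar c(v')$ for every root $v'$.
\end{enumerate}
\end{Assumption}

Let $l_i=\sum_vP(v)e(v)$ and $W_i=\sum_vP(v)\bar b(v)$, with sums over the nodes
of spell $i$. Suppose that the weights $\nu_i>0$ satisfy
\begin{equation}\label{eq:weights}
\sum_i\nu_il_i=1,\qquad\sum_i\nu_iW_i=B .
\end{equation}
From each leaf, let the chain jump to the root of spell $i$ with probability
proportional to $\nu_i$. The chain is irreducible, and $\pi(v)=\nu_iP(v)/\Gamma$
for $v$ in spell $i$, with a normalizing constant $\Gamma$. We take $\Gamma e$ as
the endowment function, which has mean one.

The household problem is homogeneous in endowments and assets. We may therefore
solve it with endowments $e$, and aggregate with the weights $\nu_iP(v)$. We use
these units from now on. By (H.\ref{H}), \eqref{eq:verify} and \eqref{eq:weights},
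there is a stationary equilibrium with capital $K^*$, in which a household enters
node $v$ with assets $w^*\bar b(v^-)$. Denote its distribution by $\mu^*$. We call
$\mu$ \emph{$\eta$-close} to $\mu^*$ if $|a_0-w^*\bar b(v_0^-)|\le\eta$ almost
surely.

\begin{Lemma}\label{lem:local}
Suppose (H.\ref{H}) holds. There is $\eta>0$ such that, if
$\sup_t|K_t-K^*|\le\eta$ and $\mu$ is $\eta$-close to $\mu^*$, the optimal plan
saves exactly at the nodes where $\bar b>0$. The amount saved is a smooth function
of the values of $K$ at the dates covered by the current spell and, for a spell in
progress at date $0$, of $a_0$. Moreover, (H.\ref{H}) persists under small changes
of the endowments, and these functions depend smoothly on the endowments.
\end{Lemma}

\begin{proof}
Set saving to zero at the nodes where $\bar b=0$. Consider a household that starts
at a root at some date, or at any node at date $0$. The equalities
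\eqref{eq:euler} at the remaining nodes of its spell are the first-order
conditions for maximizing expected utility over that spell. The map from savings
to consumption is affine and injective, so the Hessian is negative definite. The
implicit function theorem gives a smooth solution near the stationary one. There
are only finitely many such problems, so all strict inequalities in (H.\ref{H})
persist in a common neighbourhood. The resulting plan is optimal by
\eqref{eq:verify}.
\end{proof}

We now choose the spells. Fix an integer $L_1>2B+1$, and put
\[
n=\lfloor(1-\beta)^{-1}\rfloor,\qquad m=\lfloor n^{1/4}\rfloor,\qquad
L=L_2=n^2,\qquad\epsilon=1/\sigma_L .
\]
As $\beta\to1$ we have $n(1-\beta)\to1$, $\beta^n\to1/\ee$ and $n\epsilon\to1$.
Endowments not specified below are zero for the moment.
\begin{itemize}
\item \emph{Spell $0$} is a single node with endowment $1$. Here $\bar c=1$ and
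$\bar b=0$.
\item \emph{Spells $i=1,2$} are paths with nodes $j=0,\dots,L_i-1$ and endowment
$\sigma_{L_i}$ at the root. Here $\bar c_j=\beta^j$ and
$\bar b_j=\sigma_{L_i}-\sigma_{j+1}$.
\item \emph{Spell $3$} begins with a \emph{stem} of nodes $j=0,\dots,m-1$, with
endowment $\frac32+\beta^{-m}\sigma_m$ at the root. On the stem
$\bar c_j=\beta^{j-m}$, so the saving at its last node is $\frac32$. Then the
spell splits into two branches.

With probability $1-\epsilon$ it enters the \emph{common branch}. This is a node
with endowment $e_c=\frac12-2\epsilon$, followed by nodes with endowments
$2\beta^{j/2}$, $j=0,\dots,2n$. On this branch $\bar b=0$.

With probability $\epsilon$ it enters the \emph{rare branch}. This is a path with
nodes $j=0,\dots,L-1$ and endowment $\frac12$ at node $n$. On this branch
\[
\bar c_j=2\beta^j/\sigma_L,\qquad
\bar b_j=2(1-\sigma_{j+1}/\sigma_L)-\tfrac12\one_{j<n}.
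\]
\end{itemize}

These spells satisfy (H.\ref{H}) for $\beta$ close to one. On the rare branch
$\bar b_j>0$ for $j<L-1$, because $2(1-\sigma_n/\sigma_L)\to2/\ee>\frac12$. At the
last node of the stem, the Euler equation is the identity
\[
\beta=\beta\Big(\frac{1-\epsilon}{2(1-\epsilon)}+\frac{\epsilon\sigma_L}2\Big).
\]
After every other saving node, consumption is multiplied by $\beta$. Along the
common branch it is multiplied by factors larger than $\beta$. Finally,
$\bar c\le1$ at all leaves and $\bar c\ge1$ at all roots.

To make the endowments positive, we add a small constant $\iota=\iota(\beta)>0$ to
all of them, as Lemma \ref{lem:local} permits. Given parameters $D,g>0$, set
\begin{equation}\label{eq:nu}
\nu_3=\frac{8D}{nm},\qquad\nu_2=g(1-\beta)^3,
\end{equation}
and determine $\nu_1$ and then $\nu_0$ from \eqref{eq:weights}. Spell $0$ makes
the chain aperiodic.

Write $k_t=K_{t+1}-K^*$, and define the market clearing residual
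\[
\Psi^\mu(k)_t=\frac{\E[a_{t+1}]-K_{t+1}}{w^*},\qquad t\ge0,
\]
where $K_0=\E[a_0]$ and $(a_t)$ is the optimal plan. Small zeros of $\Psi^\mu$ are
equilibria. Put $\Psi=\Psi^{\mu^*}$. By Lemma \ref{lem:local}, $\Psi(k)_t$ is a
smooth function of boundedly many entries of $k$ near $t$, it vanishes at $k=0$,
and it is the same function for all large $t$. Hence $\Psi$ is a $C^1$ map from a
neighbourhood of $0$ in $\ell^2$ to $\ell^2$. Let $A=\Psi'(0)$.

To describe $A$, put $\rho=-R'(K^*)>0$ and
\[
\kappa(K)=\frac{KR(K)}{w(K)}=\frac{\alpha+(1-\delta)K^{1-\alpha}}{1-\alpha},
\qquad\kappa'=\kappa'(K^*)\ge0,
\]
and define two symbols that do not depend on $\beta$:
\[
q(z)=\rho\Big(1+B-\frac Bz\Big),\qquad
S(z)=B\sum_{i=0}^{L_1-1}\frac{(L_1-i)(L_1-i-1)}{L_1(L_1-1)}\,z^{-i}
+\frac{\kappa'}{q(z)} .
\]
We have $\operatorname{Re}q\ge\rho$ for $|z|\ge1$. A convex sequence $(x_i)$
decreasing to zero satisfies Fej\'er's inequality
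$\frac12x_0+\sum_{i\ge1}x_i\cos(i\theta)\ge0$. Hence $\operatorname{Re}S\ge B/2$ on
the circle, and therefore on $\{|z|\ge1\}\cup\{\infty\}$. By (T2), $T(q)$ and
$T(S)$ are invertible.

The following estimate drives all our results. Its proof is a direct computation,
deferred to Appendix \ref{app:lin}.

\begin{Proposition}\label{prop:lin}
The constants $\iota(\beta)>0$ can be chosen so that the following hold.
\begin{enumerate}
\item[(1)] For $(D,g)$ in any bounded subset of $(0,\infty)^2$, all weights
$\nu_i$ are positive when $\beta$ is close to one.
\item[(2)] $A=-\cM\,T(q)$ with $\cM=\cM_0+D\cM_1+g\cM_2$, where the $\cM_i$ do not
depend on $(D,g)$. Each $\cM_i$ differs from an operator $T(\phi_i)$ in finitely
many entries, and $\phi_iq$ is a Laurent polynomial.
\item[(3)] As $\beta\to1$,
\[
\|\cM_0-T(S)\|+\Big\|\cM_1-T\Big(\frac1n\sum_{i=1}^nz^i\Big)\Big\|
+\Big\|\cM_2-T\Big(\frac{1-\beta}{1-\beta/z}\Big)\Big\|\longrightarrow0 .
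\]
\end{enumerate}
\end{Proposition}

We write $\phi=\phi_0+D\phi_1+g\phi_2$. By (T1), the approximations in (3) also
hold uniformly on the circle for the symbols $\phi_i$.

\section{Indeterminacy and cycles for deterministic economies}

We first pass to the time scale $n$, on which the symbol has an explicit limit.
Put $S_0=S(1)>0$ and
\[
J(\lambda)=S_0+D\,\frac{\ee^\lambda-1}{\lambda}+\frac g{1+\lambda},\qquad
\lambda_n(z)=2n\,\frac{z-1}{z+1}.
\]
The map $\lambda_n$ sends the unit disc onto the left half-plane, and
$\lambda_n(\ee^{\ii\theta})=2\ii n\tan(\theta/2)$. Since $J(\lambda)\to S_0$ as
$\lambda\to\infty$ in the closed left half-plane, $J\circ\lambda_n$ is continuous
on the circle.

\begin{Lemma}\label{lem:scale}
As $\beta\to1$, uniformly for bounded $(D,g)$,
\[
\big\|\cM-S_0^{-1}T(J\circ\lambda_n)T(S)\big\|\to0,\qquad
\big\|\phi-S_0^{-1}(J\circ\lambda_n)\,S\big\|_\infty\to0 .
\]
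\end{Lemma}

\begin{proof}
By Proposition \ref{prop:lin}, (T1) and (T2), it suffices to compare the symbols
\[
S(z)+\frac Dn\sum_{i=1}^nz^i+\frac{g(1-\beta)}{1-\beta/z}
\qquad\text{and}\qquad S_0^{-1}J(\lambda_n(z))S(z).
\]
Write $z=\ee^{\ii\xi/n}$ with $|\xi|\le n\pi$, and fix $X\ge1$. For $|\xi|\le X$,
both symbols converge uniformly to $J(\ii\xi)$. For $|\xi|\ge X$, each of
$n|1-z|$, $n|1-\beta/z|$ and $|\lambda_n(z)|$ is at least a constant multiple of
$X$. There both symbols equal $S(z)+O(1/X)$, uniformly in $n$. Let $\beta\to1$ and
then $X\to\infty$.
\end{proof}

\begin{Lemma}\label{lem:J}
\begin{enumerate}
\item[(1)] For all $D,g>0$ we have $J(0)>0$, and $J$ has at most one pair of zeros
$\pm\ii\xi$ on the imaginary axis.
\item[(2)] For each $d\ge1$ there are $D,g>0$ such that $J$ has no zero on the
imaginary axis and at least $d+1$ zeros in the open left half-plane.
\item[(3)] Let $\xi_0=3\pi/2$. Then $J(\ii\xi_0)=0$ for
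\[
D=D_0\coloneqq\frac{\xi_0^2S_0}{\xi_0-1},\qquad
g=g_0\coloneqq\frac{(1+\xi_0^2)S_0}{\xi_0-1}.
\]
The coefficients of $D$ and $g$ in $J(\ii\xi_0)$ are linearly independent over
$\R$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) We have $J(0)=S_0+D+g$. Any zero of $J$ satisfies
\[
D(1+\lambda)\ee^\lambda=D+(D-S_0-g)\lambda-S_0\lambda^2 .
\]
Taking squared moduli at $\lambda=\ii\xi\ne0$ gives
$S_0^2\xi^2=D^2-2DS_0-(D-S_0-g)^2$, which determines $|\xi|$.

(2) Take $g=D/2$ and let $D\to\infty$. Then $J/D$ converges locally uniformly to
\[
\frac1\lambda\Big(\ee^\lambda-\frac{2+\lambda}{2+2\lambda}\Big).
\]
By Rouch\'e's theorem, this function has a zero within distance $\frac14$ of
$-\log2+2\pi\ii j$ for every large integer $j$. By Hurwitz's theorem, $J$ has at
least $d+1$ zeros in the left half-plane for all $(D,g)$ in a nonempty open subset
of $(0,\infty)^2$.

For fixed $\xi\ne0$, the equation $J(\ii\xi)=0$ is a real $2\times2$ linear system
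for $(D,g)$. If the system is singular, it has no solution, because $S_0>0$ is not
a real multiple of $1/(1+\ii\xi)$. So the parameters for which $J$ has an
imaginary zero lie on countably many smooth curves, and can be avoided.

(3) The two coefficients are $(-1+\ii)/\xi_0$ and $(1-\ii\xi_0)/(1+\xi_0^2)$. They
are independent because $\xi_0\ne1$, and substitution gives $J(\ii\xi_0)=0$.
\end{proof}

We can now show that transition paths are not unique.

\begin{Theorem}\label{thm:indet}
Let $\alpha\in(0,1)$, $\delta\in(0,1]$ and $d\ge1$. There is $\beta_0<1$ such that
for every $\beta\in(\beta_0,1)$ there are an income process and $\eta>0$ with the
following properties. The economy has exactly one stationary equilibrium
$(K^*,\mu^*)$. For every initial distribution $\eta$-close to $\mu^*$, including
$\mu^*$ itself, the set of equilibria contains a $C^1$ manifold of dimension at
least $d$. Every path in this manifold satisfies $\sum_t|K_t-K^*|^2<\infty$.
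\end{Theorem}

\begin{proof}
Choose $(D,g)$ by Lemma \ref{lem:J}(2), and use the income process of Section
\ref{sec:constr}. Its stationary equilibrium is unique by Proposition
\ref{prop:stat}.

The only pole of $J$ is the simple pole at $-1$. By the argument principle,
$J\circ\lambda_n$ has winding number $N\ge d$, independent of $n$. By (T3),
$T(J\circ\lambda_n)$ is surjective with an $N$-dimensional kernel. The map
$\lambda_1^{-1}\circ\lambda_n$ is an automorphism of the disc fixing $\pm1$. So by
(T4) these operators are unitarily equivalent for all $n$, and have right inverses
whose norm is independent of $n$.

Since $T(S)$ and $T(q)$ are fixed invertible operators, Lemma \ref{lem:scale}
shows that, for $\beta$ close to one,
\begin{equation}\label{eq:onto}
A\text{ is surjective},\qquad\dim\ker A=N,\qquad
\phi\text{ has no zero on the circle}.
\end{equation}
Fix such a $\beta$. If $\mu$ is $\eta$-close to $\mu^*$, then by Lemma
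\ref{lem:local} the difference $\Psi^\mu-\Psi$ has a bounded number of nonzero
components, each of size $O(\eta)$ in $C^1$ near $0$. For small $\eta$, the
implicit function theorem shows that the zeros of $\Psi^\mu$ near $0$ form a $C^1$
graph over a ball in $\ker A$. These zeros are equilibria from $\mu$.
\end{proof}

To obtain an equilibrium that does not converge, we place a zero of $\phi$ at a
root of unity.

\begin{Theorem}\label{thm:cycle}
Let $\alpha\in(0,1)$ and $\delta\in(0,1]$. There is $\beta_0<1$ such that for every
$\beta\in(\beta_0,1)$ there is an income process with the following properties.
The economy has exactly one stationary equilibrium. It also has an equilibrium in
which $K_t$ and the law of $(a_t,v_t)$ are periodic with least period
$p=\lfloor4n/3\rfloor$, where $n=\lfloor(1-\beta)^{-1}\rfloor$.
\end{Theorem}

\begin{proof}
Let $\zeta=\ee^{2\pi\ii/p}$, and note that $2\pi n/p\to\xi_0$. By Proposition
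\ref{prop:lin}, $\phi_0(\zeta)\to S_0$, while $\phi_1(\zeta)$ and $\phi_2(\zeta)$
converge to the two coefficients in Lemma \ref{lem:J}(3). For $\beta$ close to one
they are therefore independent over $\R$, and $\phi(\zeta)=0$ has a unique
solution $(D_\beta,g_\beta)$. This solution tends to $(D_0,g_0)$.

For $2\le|j|\le p/2$ we have $|\lambda_n(\zeta^j)|\ge4\pi n/p\ge2\xi_0$. By Lemma
\ref{lem:J}(1), the function $J$ with parameters $(D_0,g_0)$ is bounded away from
zero on $\{0\}\cup\{\ii\xi:|\xi|\ge2\xi_0\}$. By Lemma \ref{lem:scale}, for $\beta$
close to one and $(D,g)=(D_\beta,g_\beta)$,
\begin{equation}\label{eq:nonres}
\phi(\zeta^j)\ne0\qquad\text{whenever }j\not\equiv\pm1\pmod p .
\end{equation}
Fix such a $\beta$.

Consider small $p$-periodic sequences $(k_t)_{t\in\mathbb Z}$, and let every spell,
whatever its starting date, follow the plan of Lemma \ref{lem:local}. The residual
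is a smooth map $\Psi^{\rm per}(k;D,g)$ with values in $\R^p$. It vanishes at
$k=0$, where its derivative in $k$ multiplies the mode $(\zeta^{jt})_t$ by
$-(\phi q)(\zeta^j)$.

Let $V\subset\R^p$ be spanned by $u_t=\cos(2\pi t/p)$ and $\sin(2\pi t/p)$. For
$y\in V^\perp$ and small $s\ne0$, put
\[
\Phi(s,y,D,g)=s^{-1}\,\Psi^{\rm per}\big(s(u+y);D,g\big).
\]
This map extends smoothly to $s=0$ and vanishes at $(0,0,D_\beta,g_\beta)$. At this
point its derivative in $y$ is an automorphism of $V^\perp$, by
\eqref{eq:nonres}. Its derivative in $(D,g)$ is
\[
(\dot D,\dot g)\longmapsto
\Big(-\operatorname{Re}\big[(\dot D\phi_1(\zeta)+\dot g\phi_2(\zeta))\,
q(\zeta)\,\zeta^t\big]\Big)_t ,
\]
which is an isomorphism onto $V$. The implicit function theorem gives, for each
small $s\ne0$, a vector $y$ and parameters $D,g>0$ such that $k=s(u+y)$ clears the
market at all dates.

The law of $(a_t,v_t)$ is then $p$-periodic, and its value at $t=0$ is the required
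initial distribution. The first Fourier coefficient of $k$ is nonzero, so the
least period is $p$. Proposition \ref{prop:stat} gives uniqueness of the
stationary equilibrium.
\end{proof}

\section{Indeterminacy for economies with aggregate shocks}

We finally add aggregate risk. Let $(Z_t)$ be a Markov chain on a finite subset of
$\R$, with at least two states, positive transition probabilities and fixed $Z_0$.
It is independent of $a_0$ and $(v_t)$, and all households observe it. For a shock
size $\chi\in\R$, replace the prices in \eqref{eq:system} by
\[
R_t=\alpha\ee^{\chi Z_t}K_t^{\alpha-1}+1-\delta,\qquad
w_t=(1-\alpha)\ee^{\chi Z_t}K_t^\alpha .
\]
Write $\E_t$ for conditional expectation given $Z_0,\dots,Z_t$. Market clearing
becomes $K_{t+1}=\E_t[a_{t+1}]$. This is a Krusell--Smith economy with independent
aggregate and idiosyncratic shocks. For $\chi=0$, the chain $(Z_t)$ is a sunspot.

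\begin{Theorem}\label{thm:ks}
Take $\alpha,\delta,\beta$ and the income process from Theorem \ref{thm:indet},
with initial distribution $\mu^*$. For every chain $(Z_t)$ as above there is
$\chi_0>0$ such that, for $|\chi|\le\chi_0$, the equilibria include a family
parametrized injectively by a ball in an infinite-dimensional Banach space. For
$\chi=0$ there are equilibria in which, almost surely, $K_t$ does not converge.
\end{Theorem}

\begin{proof}
Let $\cX$ be the space of bounded processes $k$ such that $k_t$ is a function of
$Z_0,\dots,Z_t$, with the supremum norm. The proof of Lemma \ref{lem:local}
applies to the product of a spell with the tree of aggregate shocks over its
duration. By the Markov property there are still only finitely many concave
problems. Hence the residual $\Psi(k,\chi)$ is a $C^1$ map into $\cX$ near
$(0,0)$.

\emph{Step 1: the derivative.} Put $\Delta_\tau=\E_\tau-\E_{\tau-1}$, with
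$\E_{-1}=0$, so that $k_t=\sum_{\tau\le t}\Delta_\tau k_t$. For a matrix
$M=(M_{ij})_{i,j\ge0}$ with summable rows, define
\[
(M^\sharp k)_t=\sum_{\tau=0}^t\sum_{j\ge0}M_{t-\tau,j}\,\Delta_\tau k_{\tau+j}.
\]
We claim that $\partial_k\Psi(0,0)=A^\sharp$. The linearized budget and Euler
equations have a unique solution, and their coefficients do not depend on $Z$.
The perturbation $(\one_{t\ge\tau}\Delta_\tau k_t)_t$ is known at date $\tau$, and
has conditional mean zero at earlier dates. The equations for this perturbation
are therefore solved by making no change before $\tau$, and following the
deterministic response from $\mu^*$ afterwards. Summing over $\tau$ proves the
claim.

If $M=T(f)+C$ with $\sum_i|f_i|+\sum_{i,j}|C_{ij}|<\infty$, then $M^\sharp$ is
bounded on $\cX$. Indeed, $C^\sharp$ has norm at most $2\sum|C_{ij}|$, and the sum
over $\tau$ telescopes to give
$(T(f)^\sharp k)_t=\sum_{i\ge-t}f_i\,\E_tk_{t+i}$. For such matrices
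$(MM')^\sharp=M^\sharp M'^\sharp$, because
\begin{equation}\label{eq:news}
\Delta_\tau(M^\sharp k)_{\tau+i}=\sum_jM_{ij}\,\Delta_\tau k_{\tau+j}.
\end{equation}

\emph{Step 2: a right inverse.} The matrix $A$ differs in finitely many entries
from $T(\psi)$, where $\psi=-\phi q$. By \eqref{eq:onto}, $\psi$ is a Laurent
polynomial with no zero on the circle. Hence $C=I-A\,T(1/\psi)$ has finitely many
nonzero rows, each decaying exponentially. For each such row $i$, use
\eqref{eq:onto} to choose $x^i\in\ell^2$ such that $Ax^i$ is the $i$-th unit
vector. The sequence $x^i$ eventually solves the recurrence with constant
coefficients given by $\psi$, so it decays exponentially. Thus
\[
M=T(1/\psi)+\sum_ix^i\,C_{i\cdot}
\]
is of the form considered in Step 1, and $AM=I$. It follows that
$A^\sharp M^\sharp=I$ on $\cX$.

\emph{Step 3: equilibria.} For small $u\in\ker A^\sharp$ and small $\chi$, the
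implicit function theorem gives $r=r(u,\chi)\in\cX$ with
$\Psi(u+M^\sharp r,\chi)=0$ and $r(u,0)=o(\|u\|_\cX)$. Different $u$ give different
equilibria $k=u+M^\sharp r$, since $u=k-M^\sharp A^\sharp k$.

Choose $0\ne x\in\ker A$. It decays exponentially, as in Step 2. By
\eqref{eq:news}, the process
\[
u_t=\sum_{\tau=1}^tx_{t-\tau}\,\varepsilon_\tau
\]
lies in $\ker A^\sharp$ for every bounded martingale difference sequence
$(\varepsilon_\tau)$, and it determines that sequence. So $\ker A^\sharp$ is
infinite-dimensional.

\emph{Step 4: sunspots.} Let $\chi=0$, fix a state $z$, and take
$\varepsilon_\tau=s\,\Delta_\tau\one_{Z_\tau=z}$ with $s>0$ small. Then
$|\varepsilon_\tau|\ge sp_{\min}$, where $p_{\min}$ is the smallest transition
probability. Choose $i$ with $x_i\ne0$. The corresponding equilibrium satisfies
$\Delta_\tau k_{\tau+i}=x_i\varepsilon_\tau+o(s)$, uniformly in $\tau$ and in the
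history. For small $s$, this is bounded away from zero.

On the other hand, $k$ is bounded. By the martingale convergence theorem, almost
surely all limit points of $\E_\tau k_{\tau+i}$ and $\E_{\tau-1}k_{\tau+i}$ lie
between $\liminf k_t$ and $\limsup k_t$. Hence $\Delta_\tau k_{\tau+i}\to0$ almost
surely on the event that $k_t$ converges, and this event has probability zero.
\end{proof}

\appendix
\section{Proofs of technical results}

\subsection{Proof of Proposition \ref{prop:stat}}\label{app:stat}

Fix a constant return $R>0$ and measure assets in units of the wage. Let
$c^N(x,v)$ be optimal consumption with cash $x>0$ when $N$ further periods remain,
so that $c^0(x,v)=x$. Put
\[
C(a,v)=\Big(\beta R\,\E\big[1/c^N(x',v_1)\mid v_0=v\big]\Big)^{-1},\qquad
x'=Ra+e(v_1).
\]
With $N+1$ further periods, the saving $a$ is zero if $x\le C(0,v)$, and otherwise
solves $a+C(a,v)=x$. We prove three properties by induction on $N$.

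First, the difference quotients of $c^N$ in $x$ lie in $[1-\beta,1]$. The harmonic
mean is superadditive, so the difference quotients of $C$ in $a$ are at least
$(1-\beta)/\beta$. Those of $a$ in $x$ therefore lie in $[0,\beta]$.

Second, $x/c^N$ is nondecreasing in $x$. Third, $c^N$ is nonincreasing in $R$. Both
follow from the identities
\[
\frac a{C}=\beta\,\E\Big[\frac{Ra}{x'}\cdot\frac{x'}{c^N(x',v_1)}\Big],\qquad
\frac1{C}=\beta\,\E\Big[\frac R{x'}\cdot\frac{x'}{c^N(x',v_1)}\Big].
\]
By the induction hypothesis, the first expression is nondecreasing in $a$, and the
second is nondecreasing in $R$.

The functions $c^N$ decrease in $N$ and are at least $(1-\beta)x$. Their limit
satisfies \eqref{eq:euler} and has $a/c\le\beta/(1-\beta)$, so it is optimal by
\eqref{eq:verify}. Thus the optimal transition $a_t\mapsto a_{t+1}$ is
nondecreasing in $a_t$ and in $R$, and is $\beta R$-Lipschitz in $a_t$.

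For $R=1$ the transition is a contraction. So the invariant law with finite mean
is unique, and mean assets converge to $B$ from every initial distribution. Now
take a stationary equilibrium with $K<K^*$, so that $R(K)>1$. Compare its asset
process with the process for $R=1$, using the same initial value and the same
chain. Letting $t\to\infty$ gives $K/w(K)\ge B$. This is impossible, since
$K/w(K)=K^{1-\alpha}/(1-\alpha)$ is strictly increasing. The case $K>K^*$ is
symmetric. \qed

\subsection{Proof of Proposition \ref{prop:lin}}\label{app:lin}

\emph{Step 1: present values.} Put $Q_t=\prod_{s=1}^tR(K_s)^{-1}$ and
\[
\omega_t=Q_tw(K_t),\qquad x_t=Q_tc_t,\qquad b_t=Q_ta_{t+1},\qquad
b_{-1}=R(K_0)a_0 .
\]
The household maximizes $\E\sum_t\beta^t\log x_t$ subject to
$x_t+b_t=b_{t-1}+\omega_te(v_t)$ and $b_t\ge0$. This problem involves prices only
through $\omega$, and is homogeneous in $(\omega,b_{-1})$. Under $\mu^*$ we have
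$b_{-1}=\bar b(v_0^-)\omega_0$. Write $b_t(v)$ for the saving at date $t$ of a
household at node $v$. Then
\[
Y^i_t=\sum_{v\text{ in spell }i}P(v)\,\frac{b_t(v)}{\omega_{t+1}}
\]
depends only on the variables $h_s=\log(\omega_s/\omega_{s+1})$, $s\ge0$. Let
$\cJ_i$ be the derivative of $Y^i$ in $h$ at $h=0$. By Lemma \ref{lem:local},
$\cJ_i$ is a banded matrix that is Toeplitz outside finitely many rows. Also
$\cJ_0=0$ and $W_0=0$. We have
\[
\Psi(k)_t=\frac{w(K_{t+1})}{w^*R(K_{t+1})}
\Big(\sum_i\nu_iY^i_t-\kappa(K_{t+1})\Big),\qquad
h_t=\log\frac{w(K_t)R(K_{t+1})}{w(K_{t+1})} .
\]
Since $w'=-KR'$, the derivative of $h$ in $k$ at $0$ is $-T(q)$. At $k=0$ the
prefactor in $\Psi$ is one and the bracket vanishes. Therefore
\[
A=-\Big(\sum_i\nu_i\cJ_i+\kappa'\,T(1/q)\Big)T(q).
\]
By \eqref{eq:weights} and \eqref{eq:nu}, statement (2) holds with
\begin{gather*}
\cM_0=\frac B{W_1}\cJ_1+\kappa'\,T(1/q),\\
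\cM_1=\frac8{nm}\Big(\cJ_3-\frac{W_3}{W_1}\cJ_1\Big),\qquad
\cM_2=(1-\beta)^3\Big(\cJ_2-\frac{W_2}{W_1}\cJ_1\Big).
\end{gather*}
For fixed $\beta$, the numbers $l_i,W_i$ are continuous at $\iota=0$, and so are
the operators $\cJ_i$ in norm. It therefore suffices to establish the limits below
for $\iota=0$, and then choose $\iota(\beta)$ small enough. All $O(\cdot)$ constants
are independent of $\beta$.

\emph{Step 2: spells $1$ and $2$.} At node $j$ and date $t$, the saving is exactly
$\bar b_j\,\omega_{\max(t-j,0)}$. Hence
\[
\cJ_i=T\Big(\sum_{r\ge0}z^{-r}\sum_{j\ge r}\bar b_j\Big),\qquad i=1,2 .
\]
For spell $1$ we have $\bar b_j\to L_1-1-j$. Thus $l_1\to L_1$,
$W_1\to L_1(L_1-1)/2$, the operators $\cJ_1$ stay bounded, and $\cM_0\to T(S)$.

For spell $2$ we have $\bar b_j=(\beta^{j+1}-\beta^L)/(1-\beta)$ for $j<L$, and
$\beta^L$ decays faster than any power of $n$. Summing the geometric series gives
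\[
\Big\|(1-\beta)^3\cJ_2-T\Big(\frac{1-\beta}{1-\beta/z}\Big)\Big\|\to0,\qquad
(1-\beta)^3(l_2+W_2)\to0 .
\]
This proves the assertion about $\cM_2$.

For spell $3$ we have $l_3=O(n)$ and $W_3=O(m^2)$, so $(l_3+W_3)/(nm)\to0$. It
follows that $\nu_1W_1\to B$ and $\nu_0\to1-2B/(L_1-1)>0$, which proves (1). It
remains to show that
\begin{equation}\label{eq:goal}
\Big\|\frac8{nm}\cJ_3-T\Big(\frac1n\sum_{i=1}^nz^i\Big)\Big\|\to0 .
\end{equation}

\emph{Step 3: saving at the end of the stem.} Put $\Sigma_r=\beta^{-r}\sigma_r$ and
$y_r=\frac32+\Sigma_r$. A household starting spell $3$ at date $\tau\ge0$ has $r=m$
stem periods and cash $y_r\omega_\tau$. A household on the stem at date $0$ is
described in the same way, with $\tau=0$ and some $1\le r\le m$. The branch is
revealed at date $\tau'=\tau+r$. Present-value consumption falls by the factor
$\beta$ along the stem and along the rare branch. So the saving $b^*$ at the end
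of the stem solves
\[
\frac{\Sigma_r}{y_r\omega_\tau-b^*}
=\frac{1-\epsilon}{b^*+e_c\,\omega_{\tau'}}
+\frac1{b^*+\frac12\omega_{\tau'+n}} .
\]
Normalize the stationary value of $\omega$ to one, and denote first variations by
dots. At $b^*=\frac32$,
\[
\Big(\frac1{\Sigma_r}+\frac1{4(1-\epsilon)}+\frac14\Big)\dot b^*
=\frac{y_r}{\Sigma_r}\,\dot\omega_\tau
-\frac{e_c}{4(1-\epsilon)}\,\dot\omega_{\tau'}
-\frac18\,\dot\omega_{\tau'+n}.
\]
Since $\Sigma_r\ge r\ge1$, this gives
\begin{equation}\label{eq:bstar}
\dot b^*=O(1)\,\dot\omega_\tau+O(1)\,\dot\omega_{\tau'}-u_r\,\dot\omega_{\tau'+n},
\qquad 0<u_r\le\tfrac14,\qquad u_m\to\tfrac14 .
\end{equation}
Each saving $b_t(v)$ is homogeneous of degree one in $\omega$. If its variation is
$\sum_s\gamma_s\dot\omega_s$, then the variation of $b_t(v)/\omega_{t+1}$ is
$\sum_s\gamma_s(\dot\omega_s-\dot\omega_{t+1})$, where
\begin{equation}\label{eq:convert}
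\dot\omega_s-\dot\omega_{t+1}=
\begin{cases}
\dot h_s+\dots+\dot h_t,&s\le t,\\
-(\dot h_{t+1}+\dots+\dot h_{s-1}),&s>t .
\end{cases}
\end{equation}

\emph{Step 4: the contribution of the stem.} At date $t=\tau+j$, with $j<r$, the
saving is
\[
(1-\vartheta_j)\,y_r\omega_\tau+\vartheta_jb^*,\qquad
\vartheta_j=\sigma_{j+1}/\sigma_r\in(0,1].
\]
By \eqref{eq:bstar} and \eqref{eq:convert}, its contribution to $\dot Y^3_t$ is
\[
\vartheta_ju_r\sum_{s=t+1}^{t+n}\dot h_s
+O(m)\sum_{|s-t|\le m}|\dot h_s|+O(1)\sum_{s=t+n+1}^{t+n+m}|\dot h_s| .
\]
Sum over the $m$ nodes of the stem and multiply by $8/(nm)$. By Young's
convolution inequality, the two error terms give an operator of norm $O(m^2/n)$.

The main term has the form $\gamma_t\sum_{s=t+1}^{t+n}\dot h_s$, with
$0\le\gamma_t\le2/n$. For $t\ge m$ all households on the stem have $r=m$. Since
$\beta^m\to1$, for these $t$ we get
\[
n\gamma_t=\frac{8u_m}m\sum_{j=0}^{m-1}\frac{\sigma_{j+1}}{\sigma_m}
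\longrightarrow1 .
\]
In the rows $t<m$, replacing $\gamma_t$ by $1/n$ changes the operator by at most
$\sqrt{m/n}$ in Hilbert--Schmidt norm. Hence the stem contributes
$T(n^{-1}\sum_{i=1}^nz^i)+o(1)$ to $\frac8{nm}\cJ_3$.

\emph{Step 5: the contribution of the branches.} There is no saving on the common
branch. At node $j$ of the rare branch, reached at date $t=\tau'+j$, the saving is
\[
\Big(1-\frac{\sigma_{j+1}}{\sigma_L}\Big)
\Big(b^*+\tfrac12\omega_{\tau'+n}\Big)-\tfrac12\one_{j<n}\,\omega_{\tau'+n}.
\]
If instead the household is at node $j_0\le j$ of this branch at date $0$, then
$\tau'=-j_0$, and its initial assets are $b^0\omega_0$ with $b^0\le2\beta^{j_0}$.
Its saving is
\[
\frac{\sigma_L-\sigma_{j+1}}{\sigma_L-\sigma_{j_0}}
\Big(b^0\omega_0+\tfrac12\one_{j_0\le n}\,\omega_{\tau'+n}\Big)
-\tfrac12\one_{j<n}\,\omega_{\tau'+n}.
\]
The two prefactors are at most $\beta^j$ and $\beta^{j-j_0}$ respectively, and
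$\one_{i\le n}=O(\beta^i)$. In both cases, therefore, the variation is a
combination of at most three values $\dot\omega_s$, with $t-j-m\le s\le t+n$ and
coefficients $O(\beta^j)$. By \eqref{eq:convert}, this node contributes
\[
O(\epsilon\beta^j)\sum_{s=\max(t-j-m,0)}^{t+n}|\dot h_s|
\]
to $\dot Y^3_t$. By Young's inequality, the whole branch contributes to
$\frac8{nm}\cJ_3$ an operator of norm
\[
O\Big(\frac\epsilon{nm}\sum_{j\ge0}\beta^j(j+m+n+1)\Big)=O(1/m).
\]
Together with Step 4, this proves \eqref{eq:goal}. \qed

\end{document}
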